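\documentclass[12pt,a4paper]{amsart}
\calclay\numberwithin{equation}{section}
\allowdisplaybreaks
\usepackage{amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\G{\mathbb{G}}
\def\T{\mathbb{T}}
\def\bP{\mathbf{P}}
\def\bE{\mathbf{E}}
\def\cU{\mathcal{U}}
\def\dd{\mathrm{d}}

\begin{document}

\title[Yaglom limits of killed L\'evy processes]{Yaglom limits of killed L\'evy processes and branching killed L\'evy processes without regularity assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a conditioned local limit theorem for every aperiodic, non-monotone L\'evy process or random walk $\xi$ killed below the origin. The probability of going from $x$ to $y$ in time $t$ without being killed is asymptotic to the unkilled probability divided by $t$, times a product of two renewal functions. No moment, Cram\'er or regular variation condition is needed. It follows that the killed process has a Yaglom limit if and only if $\bE_0e^{\lambda\xi_1}<1$ for some $\lambda>0$. We also prove the local ratio theorem for the first passage times of every aperiodic oscillating walk on $\Z$, a question going back to Kesten. For branching killed L\'evy processes, we give a necessary and sufficient condition for the survival probability to be asymptotically proportional to the mean population size, and under this condition we settle the existence of the Yaglom limit of the whole point process. The condition involves a threshold for the growth rate which can lie strictly inside the subcritical phase.
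\end{abstract}

\subjclass[2020]{Primary: 60G51, 60J80; Secondary: 60G50, 60F05}
\keywords{Killed L\'evy process, branching killed L\'evy process, conditioned local limit theorem, ratio limit theorem, survival probability, Yaglom limit}
\maketitle

\section{Introduction}

\subsection{Background and motivation}

Let $(\xi_t,\bP_x)$ be a real L\'evy process and let $\tau:=\inf\{t:\xi_t<0\}$. Consider a population which starts from one particle at $x>0$. The particles move as independent copies of $\xi$ and are removed when they enter $(-\infty,0)$. At rate $\beta>0$, each particle is replaced by a random number of children with law $(p_k)_{k\ge0}$ and mean $m<\infty$. This is the branching killed L\'evy process. We write $\P_x$ for its law, $Z_t$ for the point measure formed by the particles alive at time $t$, and $\zeta$ for the extinction time. With $r:=\beta(m-1)$, the many-to-one formula reads
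\begin{equation}\label{mto}
\E_x\int f\,\dd Z_t=e^{rt}P_tf(x),\qquad\text{where } P_tf(x):=\bE_x[f(\xi_t);\tau>t].
\end{equation}
When the population dies out, there are two basic questions. How fast does $\P_x(\zeta>t)$ decay? Does the law of $Z_t$ given $\zeta>t$ converge, that is, is there a Yaglom limit?

For Brownian motion with drift, these questions were studied by Kesten \cite{K78} and by Harris and Harris \cite{HH} when $m>1$, and by Hou, Ren, Song and Zhu \cite{HRSZ} when $m<1$. For motions with jumps, Profeta \cite{Pr} considered spectrally negative processes, and Hou, Ren and Song \cite{HRS} considered the case $m=1$. Our starting point is the paper of Ren, Song and Zhu \cite{RSZ}, which treats $m<1$ under the condition
\begin{equation}\label{LlogL}
\sum_{k\ge1}k(\log k)p_k<\infty .
\end{equation}
They found the decay of the survival probability and the conditional limit law of the rightmost position. They assume that $\xi_1$ has a moment of order $2+\delta$ and, when the drift is negative, that the Laplace exponent has a critical point in the interior of its domain. They also studied the all-time maximum, which we do not consider; see \cite{HZ} for later work on it.

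The hypotheses on the motion come from the problem of a single killed particle, which has been solved one class of processes at a time. For random walks with negative drift, Iglehart \cite{Ig} obtained the Yaglom limit under Cram\'er's condition. Doney \cite{D89} and Bertoin and Doney \cite{BD} studied further classes defined by regular variation, and Kyprianou and Palmowski \cite{KP} obtained the Yaglom limit for corresponding classes of L\'evy processes. Denisov and Shneer \cite{DS} reduced the asymptotics of $\bP_x(\tau>t)$ to a subexponentiality hypothesis on $\bP_0(\xi_t\ge0)/t$, which they verified in several cases. Kesten \cite{K95} proved a ratio limit theorem for Markov chains with bounded jumps. For oscillating processes, local theorems are known in the domain of attraction of a stable law \cite{VW,D12,CC,DR}. The existence of quasi-stationary distributions, a weaker property than the existence of a Yaglom limit, is studied in \cite{GJ,Ya}.

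We show that this division into classes is unnecessary. One asymptotic formula holds for all aperiodic, non-monotone L\'evy processes and random walks, and it decides when the Yaglom limit exists. We then apply it to the branching process, for all values of $m$.

\subsection{Main results}

The results on a single particle hold in continuous and in discrete time. Thus either $\T=[0,\infty)$ and $\xi$ is a L\'evy process, or $\T=\{0,1,2,\dots\}$ and $\xi$ is a random walk. In the second case $\dd t$ is the counting measure. We make the following two assumptions throughout.

\medskip
{\bf (A1)} $\bP_0(\xi_1>0)>0$ and $\bP_0(\xi_1<0)>0$.

{\bf (A2)} Either the law of $\xi_1$ is not carried by any set $a+d\Z$, and then we put $\G=\R$; or $\xi$ is integer-valued under $\bP_0$ and the differences of the possible values of $\xi_1$ generate $\Z$, and then we put $\G=\Z$.
\medskip

We write $\G_+=\G\cap[0,\infty)$, and $\ell$ for the Lebesgue measure if $\G=\R$ and the counting measure if $\G=\Z$. All starting points lie in $\G$.

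\begin{remark}
Up to a change of scale, the only non-monotone L\'evy processes excluded by {\bf (A2)} are lattice compound Poisson processes with a non-zero drift added. They have no Yaglom limit, since the position modulo the span is a non-constant periodic function of time.
\end{remark}

Let $\Psi(\lambda):=\log\bE_0e^{\lambda\xi_1}\in(-\infty,\infty]$. This function is lower semicontinuous and strictly convex on its domain, and by {\bf (A1)} it tends to infinity as $|\lambda|\to\infty$. Hence it has a unique minimizer $\lambda_*\in\R$. The minimizer may be an endpoint of the domain, and the domain may be $\{0\}$. Put $\rho:=-\Psi(\lambda_*)\ge0$ and define the Esscher transform
\begin{equation}\label{esscher}
\frac{\dd\bP^*_x}{\dd\bP_x}\Big|_{\mathcal F_t}=e^{\lambda_*(\xi_t-x)+\rho t}.
\end{equation}
Note that $\lambda_*>0$ if and only if $\bE_0e^{\lambda\xi_1}<1$ for some $\lambda>0$.

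Let $\cU^+$ and $\cU^-$ be the renewal measures, on $\T\times\G_+$, of the ascending and descending ladder processes under $\bP^*_0$. We normalize them by
\begin{equation}\label{fristedt}
\int e^{-qt-\theta y}\,\cU^\pm(\dd t,\dd y)=\exp\int_{t>0}\bE^*_0\big[e^{-qt-\theta|\xi_t|}-\chi(t);\,\xi_t\in H^\pm\big]\frac{\dd t}{t}
\end{equation}
for $q>0$ and $\theta\ge0$. Here $H^+=[0,\infty)$ and $H^-=(-\infty,0)$, while $\chi(t)=e^{-t}$ in continuous time and $\chi=0$ in discrete time. Put $U^\pm(\dd y):=\cU^\pm(\T,\dd y)$ and
\[
h(x):=e^{\lambda_*x}U^-([0,x]),\qquad \widehat h(y):=e^{-\lambda_*y}U^+([0,y]),\qquad D(t):=\frac{\bE^*_0e^{-|\xi_t|}}{\int e^{-|y|}\ell(\dd y)}.
\]
The function $D$ plays the role of the density of $\xi_t$ at the origin under $\bP^*_0$. By Lemma \ref{L:ratio} below, $D(t)\sim\bP^*_0(0\le\xi_t<1)$ and $D(t)=e^{-o(t)}$.

Our first result is the conditioned local limit theorem.

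\begin{theorem}\label{T:local}
Let $x\in\G_+$. Let $f$ be a Borel function on $\G_+$ which is continuous $\ell$-a.e. and satisfies $\sup_y e^{-\theta y}|f(y)|<\infty$ for some $\theta<\lambda_*$. Then
\[
\lim_{t\to\infty}\frac{te^{\rho t}}{D(t)}\,\bE_x[f(\xi_t);\tau>t]=h(x)\int_{\G_+}f(y)\widehat h(y)\,\ell(\dd y).
\]
In particular, if $\G=\Z$, then for all $x,y\in\G_+$,
\begin{equation}\label{ballot}
\bP_x(\xi_t=y,\ \tau>t)\sim U^-([0,x])\,U^+([0,y])\,\frac{\bP_x(\xi_t=y)}{t}.
\end{equation}
\end{theorem}

\begin{remark}
If $\lambda_*$ is interior to the domain of $\Psi$, then $D(t)\sim(2\pi\Psi''(\lambda_*)t)^{-1/2}$, and we get the $t^{-3/2}e^{-\rho t}$ asymptotics of \cite{Ig} and \cite[Theorem 3.5]{RSZ}. For asymptotically stable walks, \eqref{ballot} is contained in \cite{D12,CC}. In general $D$ need not be regularly varying.
\end{remark}

The next theorem solves the Yaglom problem for a single particle.

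\begin{theorem}\label{T:yaglom}
Let $x,x'>0$ and $s\in\T$.
\begin{enumerate}
\item If $\lambda_*>0$, then, with $\kappa:=\int e^{-\lambda_*y}U^+(\dd y)$,
\begin{equation}\label{surv}
\bP_x(\tau>t)\sim\kappa\,h(x)\,\frac{\bP_0(\xi_t\ge0)}{t}.
\end{equation}
Moreover, $\bP_x(\xi_t\in\cdot\,|\,\tau>t)$ converges weakly to the probability measure $\nu$ on $\G_+$ which is proportional to $\widehat h(y)\ell(\dd y)$, and $\nu P_s=e^{-\rho s}\nu$.
\item If $\lambda_*\le0$, then $\bP_x(\xi_t\le A\,|\,\tau>t)\to0$ for every $A$, so there is no Yaglom limit, and $\bP_x(\tau>t+s)\sim\bP_x(\tau>t)$.
\item If $\lambda_*\ge0$, then $\bP_x(\tau>t+s)/\bP_{x'}(\tau>t)\to e^{-\rho s}h(x)/h(x')$.
\end{enumerate}
\end{theorem}

The case left out of (3) is elementary: if $\lambda_*<0$, then $\xi$ drifts to $+\infty$ and $\bP_x(\tau>t)\to\bP_x(\tau=\infty)>0$. A formula of the form \eqref{surv} was proved in \cite{DS} under the regularity hypothesis mentioned above. The point here is that it always holds when $\lambda_*>0$.

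Theorem \ref{T:local} also gives a local version of (3). The question whether this holds for all aperiodic recurrent walks goes back to Kesten \cite{K63}. For asymptotically stable walks it was proved by Doney \cite{D12}.

\begin{theorem}\label{T:kesten}
Let $\xi$ be an oscillating random walk with $\G=\Z$. Then for every integer $x\ge0$,
\[
\lim_{n\to\infty}\frac{\bP_x(\tau=n)}{\bP_0(\tau=n)}=U^-([0,x]).
\]
\end{theorem}

We now return to the branching process, so $\xi$ is a L\'evy process. We exclude the trivial case $p_1=1$. Define
\[
r_*:=\lambda_*\Psi'(\lambda_*-)-\Psi(\lambda_*)\quad\text{if }\lambda_*>0,\qquad r_*:=0\quad\text{if }\lambda_*\le0 .
\]
If $\lambda_*>0$, then $0<r_*\le\rho$ by strict convexity, and $r_*=\rho$ if and only if $\Psi'(\lambda_*-)=0$.

\begin{theorem}\label{T:survival}
Let $x>0$.
\begin{enumerate}
\item The limit
\[
C_*:=\lim_{t\to\infty}\frac{\P_x(\zeta>t)}{e^{rt}\,\bP_x(\tau>t)}
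\]
exists and does not depend on $x$. It is positive if and only if \eqref{LlogL} holds and $r<r_*$.
\item If $\lambda_*>0$ and $r<\rho$, then $t^{-1}\log\P_x(\zeta>t)\to r-\rho$, whether or not $C_*>0$.
\end{enumerate}
\end{theorem}

We equip the space of finite point measures on $\G_+$ with the weak topology.

\begin{theorem}\label{T:branchingyaglom}
Suppose that \eqref{LlogL} holds and $r<r_*$. Let $x>0$.
\begin{enumerate}
\item If $\lambda_*>0$, then $\P_x(Z_t\in\cdot\,|\,\zeta>t)$ converges weakly to a law $\mathbf Q$ on non-zero finite point measures. This law does not depend on $x$, and $\P_{\mathbf Q}(Z_s\in\cdot\,,\,\zeta>s)=e^{(r-\rho)s}\mathbf Q$ for all $s\ge0$.
\item If $\lambda_*\le0$, then $\P_x(Z_t([0,A])>0\,|\,\zeta>t)\to0$ for every $A$.
\end{enumerate}
\end{theorem}

\begin{remark}
If $m<1$, then $r<r_*$ automatically. So Theorems \ref{T:survival} and \ref{T:branchingyaglom} extend \cite[Theorem 1.1 and Corollary 1.3(3)]{RSZ} to every motion satisfying {\bf (A1)} and {\bf (A2)}, with the rightmost position replaced by the whole configuration. If $\lambda_*>0$ and $\Psi'(\lambda_*-)=0$, they cover the entire subcritical phase $r<\rho$.
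\end{remark}

\begin{remark}
It can happen that $r_*<\rho$. For example, let $\xi$ be a compound Poisson process with L\'evy measure $y^{-3}e^{-y}1_{\{y>1\}}\dd y$, plus a drift $-d$ with $d>1$. Then $\lambda_*=1$ and $r_*=\rho-(d-1)$. For $r_*\le r<\rho$, the survival probability still has the same exponential rate as the first moment. However, the mean number of survivors given survival tends to infinity, even for binary branching. This phase does not occur for Brownian motion. The threshold $r_*$ has the same form as Kabluchko's persistence criterion \cite{Ka} for branching random walks without killing. We do not determine the exact order of $\P_x(\zeta>t)$, or the existence of a Yaglom limit, when $C_*=0$.
\end{remark}

\subsection{Proof strategies and organization of the paper}

By \eqref{fristedt}, $\cU^\pm$ is a convolution exponential of $t^{-1}\bP^*_0(\xi_t\in\dd y)\dd t$. It has long been known that the asymptotics of such an exponential can be found when $D(t)/t$ is a subexponential density; see \cite{CNW,EH,DS}. Earlier work checks this property by computing $D$, and this is where assumptions on $\xi$ enter. Our main observation is that
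\begin{equation}\label{key}
D(s)D(t-s)\le\frac{C\,D(t)}{\sqrt{1+s\wedge(t-s)}},\qquad 0\le s\le t,
\end{equation}
for every $\xi$. Indeed, $D(s)D(t-s)/D(t)$ is essentially the probability that a bridge of length $t$ is near the origin at time $s$. The increments of a bridge are exchangeable, so the Littlewood--Offord inequality bounds this probability without any knowledge of $D$. Since $\int^\infty s^{-3/2}\dd s<\infty$, inequality \eqref{key} supplies the subexponentiality.

Section \ref{S:prelim} contains the Wiener--Hopf identities, a ratio theorem for the unkilled process and the proof of \eqref{key}. Theorems \ref{T:local} and \ref{T:yaglom} are proved in Section \ref{S:local}, and Theorem \ref{T:kesten} in Section \ref{S:kesten}. In Section \ref{S:branching} we combine Theorem \ref{T:local} with a Feynman--Kac representation, as in \cite{HRSZ,RSZ}, to prove Theorems \ref{T:survival} and \ref{T:branchingyaglom}.

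The letters $c$ and $C$ denote positive constants which may change from line to line. They may depend on the model and on fixed parameters such as $x$ and $\theta$, but not on the time variables or on the cutoffs $K$ and $R$. We write $\mu(f)=\int f\,\dd\mu$.

\section{Preliminaries}\label{S:prelim}

In this section we work under $\bP^*_0$. Assumptions {\bf (A1)} and {\bf (A2)} still hold, and $\bE^*_0e^{\lambda\xi_1}\ge1$ for all $\lambda\in\R$. Let $\mu_t$ be the law of $\xi_t$. Put $\mu^\pm_t(\dd y):=\bP^*_0(|\xi_t|\in\dd y,\,\xi_t\in H^\pm)$ for $t>0$, and $\mu_0^\pm:=0$.

We first recall some facts from fluctuation theory; see \cite[Chapter 6]{Ky} and \cite[Chapters XII and XVIII]{Fe}. Formula \eqref{fristedt} is Fristedt's formula in continuous time and the Spitzer--Baxter identity in discrete time. For a random walk,
\begin{equation}\label{dual}
\cU^\pm(\{n\},\dd y)=\bP^*_0(\xi_1,\dots,\xi_n\in H^\pm,\ |\xi_n|\in\dd y),\qquad n\ge0.
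\end{equation}
Since $U^\pm$ are renewal measures, $0<U^\pm([0,y])\le C(1+y)$ for $y>0$. The measure $U^+$ is finite if $\xi$ drifts to $-\infty$ under $\bP^*_0$. With $\underline\xi_t:=\inf_{s\le t}\xi_s$, the Wiener--Hopf factorization states that
\begin{equation}\label{WH}
\bP^*_0(-\underline\xi_t\in\dd z,\ \xi_t-\underline\xi_t\in\dd w)\,\dd t=\int_{s\in\T}\cU^-(\dd s,\dd z)\,\cU^+(\dd t-s,\dd w).
\end{equation}
No constant appears here, because for $\theta=0$ the product of the two transforms in \eqref{fristedt} is $\int_\T e^{-qt}\dd t$.

Differentiating \eqref{fristedt} in $q$ gives $t\,\cU^\pm(\dd t,\dd y)=\cU^\pm*(\mu^\pm_t(\dd y)\dd t)$, where the convolution is in time and space. Thus $\cU^\pm(\dd t,\dd y)=q^\pm_t(\dd y)\dd t$ on $\{t>0\}$, where
\begin{equation}\label{baxter}
t\,q^\pm_t(\dd y):=\int_{[0,t)\times\G_+}\cU^\pm(\dd s,\dd z)\,\mu^\pm_{t-s}(\dd y-z).
\end{equation}
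This identity is classical, and it is also a main tool in \cite{VW}.

The next lemma is essentially Stone's ratio limit theorem \cite{St67}. We give a proof, because we need it in continuous time and with exponential weights.

\begin{lemma}\label{L:ratio}
As $t\to\infty$, we have $D(t)=e^{-o(t)}$, and $D(t+s)/D(t)\to1$ uniformly for $s$ in bounded sets. For every $\theta>0$, the measure $e^{-\theta|y|}\mu_t(\dd y)/D(t)$ converges weakly on $\G$ to $e^{-\theta|y|}\ell(\dd y)$.
\end{lemma}

\begin{proof}
{\bf Step 1.} Let $J^\delta$ be the open $\delta$-neighborhood of a set $J$. Call a pair $(s,w)$, with $|s|\in\T$ and $w\in\G$, admissible if for all $\varepsilon,\delta>0$ there are $c>0$ and $t_0$ such that
\begin{equation}\label{adm}
\mu_{t+s}(J)\le(1+\varepsilon)\mu_t(J^\delta+w)+e^{-ct}\qquad\text{for all Borel $J$ and all }t\ge t_0.
\end{equation}
We claim that every pair is admissible. Let $s>0$, $z\in\operatorname{supp}\mu_s$, $B=(z-\delta,z+\delta)$ and $n=\lfloor t/s\rfloor$. By exchangeability of the increments, for every Borel set $A$,
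\[
\int_B\mu_s(\dd z')\mu_{t-s}(A-z')=\bE^*_0\Big[\frac1n\sum_{i=1}^n1_B(\xi_{is}-\xi_{(i-1)s});\ \xi_t\in A\Big].
\]
By Hoeffding's inequality, the average lies between $(1-\varepsilon)\mu_s(B)$ and $(1+\varepsilon)\mu_s(B)$ outside an event of exponentially small probability. For $A=J^\delta+z$ the left side is at least $\mu_s(B)\mu_{t-s}(J)$. For $A=J$ it is at most $\mu_s(B)\mu_{t-s}(J^\delta-z)$. Hence $(-s,z)$ and $(s,-z)$ are admissible. Sums of admissible pairs are admissible, and for fixed $s$ the admissible $w$ form a closed set. By {\bf (A2)}, all pairs $(0,w)$ are admissible, and the claim follows.

{\bf Step 2.} Put $T_t(y):=\bE^*_0(1-|\xi_t-y|)^+$. Suppose that $t_n\to\infty$, $y_n\in\G$ and $T_{t_n}(y_n)\ge e^{-o(t_n)}$. We claim that, for each $s\in\T$,
\begin{equation}\label{vague}
\mu_{t_n+s}(y_n+\cdot)/T_{t_n}(y_n)\to\ell\qquad\text{vaguely}.
\end{equation}
These measures are locally bounded, by \eqref{adm} applied to small sets which are shifted into $y_n+[-\frac12,\frac12]$. Take a subsequence along which they converge to $\sigma_s$, and along which the corresponding measures for $s=0$ converge to $\sigma_0$. Letting $\varepsilon,\delta\to0$ in \eqref{adm}, we get $\sigma_s(J)\le\sigma_0(J+w)$ and $\sigma_0(J)\le\sigma_s(J+w)$ for all compact $J$ and all $w\in\G$. So $\sigma_s=\sigma_0$ is translation invariant. Since $\int(1-|y|)^+\sigma_0(\dd y)=1$, it equals $\ell$.

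Consequently, for each $\varepsilon>0$ there is $c>0$ such that, for all large $t$,
\begin{equation}\label{step}
T_t(y\pm1)\le(1+\varepsilon)T_t(y)+e^{-ct},\qquad y\in\Z .
\end{equation}
Otherwise there would be $t_n\to\infty$ and neighboring integers $y_n,y_n'$ with $T_{t_n}(y_n)>(1+\varepsilon)T_{t_n}(y_n')+e^{-t_n/n}$, contrary to \eqref{vague}. Iterating \eqref{step} gives
\begin{equation}\label{chain}
T_t(y)\le(1+\varepsilon)^{|y|}\big(T_t(0)+\varepsilon^{-1}e^{-ct}\big),\qquad y\in\Z .
\end{equation}

{\bf Step 3.} Cram\'er's theorem on $\R$ holds without moment assumptions \cite[Theorem 2.2.3]{DZ}. Its rate function at $0$ is $-\inf_\lambda\log\bE^*_0e^{\lambda\xi_1}=0$. Therefore $\mu_t([-\delta t,\delta t])=e^{-o(t)}$ for every $\delta>0$. This extends from integer to real $t$ because the variables $\xi_s$, $s\le1$, are tight. The functions $(1-|\cdot-y|)^+$, $y\in\Z$, sum to one. So \eqref{chain} with $\varepsilon=1$ gives
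\[
e^{-o(t)}\le(2\delta t+3)\,2^{\delta t+1}\big(T_t(0)+e^{-ct}\big).
\]
As $\delta$ is arbitrary, $T_t(0)=e^{-o(t)}$. Now \eqref{vague} applies with $y_n=0$. Moreover, by \eqref{chain}, for each $\varepsilon>0$ and all large $t$ we have $T_t(y)\le2(1+\varepsilon)^{|y|}T_t(0)$ for all $y\in\Z$. It follows that $e^{-\theta|y|}\mu_{t+s}(\dd y)/T_t(0)\to e^{-\theta|y|}\ell(\dd y)$ weakly. In particular, $D(t+s)\sim T_t(0)$ for each $s$. Local uniformity in $s$ follows from the uniform convergence theorem \cite[Theorem 1.2.1]{BGT}, applied to the slowly varying function $D(\log t)$.
\end{proof}

Since $D$ is positive and continuous, Lemma \ref{L:ratio} shows that, for fixed $\theta,\varepsilon>0$,
\begin{equation}\label{potter}
\int e^{-\theta|y|}\mu_t(\dd y)\le CD(t),\qquad \frac{D(t-s)}{1+t-s}\le Ce^{\varepsilon s}\frac{D(t)}{1+t},\qquad 0\le s\le t.
\end{equation}

We will use Erd\H{o}s's form of the Littlewood--Offord inequality \cite{Er}. Let $\epsilon_i$ be independent fair signs, and suppose that at least $N\ge1$ of the real numbers $b_i$ satisfy $|b_i|\ge b>0$. Then the finite sum $\sum_i\epsilon_ib_i$ lies in any given open interval of length $2b$ with probability at most $N^{-1/2}$.

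\begin{lemma}\label{L:bridge}
For all $0\le s\le t$ in $\T$ and all Borel $g:\G\to[0,1]$,
\begin{equation}\label{bridge}
\bE^*_0[g(\xi_t);\,0\le\xi_s<1]\le\frac{C\,\bE^*_0g(\xi_t)}{\sqrt{1+s\wedge(t-s)}}+Ce^{-ct},
\end{equation}
where $c$ and $C$ depend only on the law of $\xi$. Moreover, \eqref{key} holds.
\end{lemma}

\begin{proof}
Put $k=\lfloor s\rfloor$, $k'=\lfloor t-s\rfloor$, $n=k+k'$ and $j=k\wedge k'$. We may assume that $j\ge2$. Let $X_1,\dots,X_k$ be the unit increments of $\xi$ in $[0,k]$, and let $X_{k+1},\dots,X_n$ be those in $[s,s+k']$. Let $\mathcal H$ be generated by the unordered collection $\{X_1,\dots,X_n\}$ and by the increments over $[k,s]$ and $[s+k',t]$. Then $\xi_t$ is $\mathcal H$-measurable, and given $\mathcal H$ the $X_i$ appear in uniformly random order.

By {\bf (A1)} there are $b,p>0$ with $\bP^*_0(\xi_1\le-b)\ge2p$ and $\bP^*_0(\xi_1\ge b)\ge2p$. Let $n_-$ and $n_+$ count the indices with $X_i\le-b$ and with $X_i\ge b$. The event $E:=\{n_-\wedge n_+\ge pn\}$ belongs to $\mathcal H$, and $\bP^*_0(E^c)\le Ce^{-ct}$.

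For $i\le j$, let $I_i$ be the indicator that one of $X_i,X_{k+i}$ is at most $-b$ and the other is at least $b$. Put $N=\sum_{i\le j}I_i$. For $i\ne i'$,
\[
\bE^*_0[I_i|\mathcal H]=\frac{2n_-n_+}{n(n-1)},\qquad \bE^*_0[I_iI_{i'}|\mathcal H]=\frac{4n_-(n_--1)n_+(n_+-1)}{n(n-1)(n-2)(n-3)}.
\]
So the conditional covariances are at most $C/n$. On $E$, the variable $N$ has conditional mean at least $2p^2j$ and conditional variance at most $Cj$. Hence $\bP^*_0(N<p^2j\,|\,\mathcal H)\le C/j$ on $E$.

Now condition also on each unordered pair $\{X_i,X_{k+i}\}$, $i\le j$, and on each unpaired increment. This determines $N$. The conditional law of $\xi_s$ is that of a constant plus $\sum_{i\le j}\epsilon_i|X_i-X_{k+i}|/2$, and at least $N$ of these coefficients are $b$ or more. By the Littlewood--Offord inequality,
\[
\bP^*_0(0\le\xi_s<1\,|\,\mathcal H)\le Cj^{-1/2}\qquad\text{on }E.
\]
Multiplying by $g(\xi_t)$ and taking expectations gives \eqref{bridge}.

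To prove \eqref{key}, we may assume by symmetry that $s\ge t/2$. We may also assume that $t$ is large. Then $D(s)\le2\mu_s([0,1))$ by Lemma \ref{L:ratio}. By independence of the increments,
\[
D(s)D(t-s)\le C\,\bE^*_0\big[e^{-|\xi_t|};\,0\le\xi_s<1\big].
\]
Apply \eqref{bridge}, and note that $e^{-ct}\le C(1+t)^{-1/2}D(t)$ by Lemma \ref{L:ratio}.
\end{proof}

We will combine Lemma \ref{L:bridge} with the following bound, which is obtained by splitting the integral at $t/2$:
\begin{equation}\label{integral}
\int_{(K,t)}\frac{\dd s}{s\sqrt{1+s\wedge(t-s)}}\le\frac{C}{\sqrt K},\qquad 1\le K\le t.
\end{equation}

\section{Conditioned limit theorems for L\'evy processes and random walks}\label{S:local}

We first find the asymptotic behavior of the measures $q^\pm_t$ in \eqref{baxter}.

\begin{lemma}\label{L:ladder}
For every $\theta>0$, as $t\to\infty$, we have the weak convergences on $\G_+$
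\begin{align*}
\frac{t}{D(t)}\,e^{-\theta y}q^+_t(\dd y)&\to e^{-\theta y}\,U^+([0,y])\,\ell(\dd y),\\
\frac{t}{D(t)}\,e^{-\theta y}q^-_t(\dd y)&\to e^{-\theta y}\,U^-([0,y))\,\ell(\dd y).
\end{align*}
\end{lemma}

\begin{proof}
Fix a sign and $\theta>0$, and put
\[
Q(t)=\int e^{-\theta y}q^\pm_t(\dd y),\qquad A(t)=\int e^{-\theta y}\mu^\pm_t(\dd y),\qquad \sigma(\dd s)=\int_{y\in\G_+}e^{-\theta y}\,\cU^\pm(\dd s,\dd y).
\]
The measure $\sigma$ is finite and has density $Q$ on $\{s>0\}$. By \eqref{baxter},
\begin{equation}\label{Qeq}
tQ(t)=\int_{[0,K]}A(t-s)\,\sigma(\dd s)+\int_{(K,t)}A(t-s)Q(s)\,\dd s,\qquad t>K\ge1.
\end{equation}
By Lemma \ref{L:ratio} and \eqref{potter}, $A\le CD$ and $A(t)/D(t)\to c_\theta:=\int_{H^\pm}e^{-\theta|y|}\ell(\dd y)$.

Let $B(T):=\sup_{K<t\le T}tQ(t)/D(t)$. This is finite, since $tQ(t)\le\sigma(\T)$. The first term in \eqref{Qeq} is at most $C_KD(t)$ for some constant $C_K$. For $t\le T$, by \eqref{key} and \eqref{integral}, the second term is at most
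\[
CB(T)\int_{(K,t)}\frac{D(t-s)D(s)}{s}\,\dd s\le\frac{C}{\sqrt K}\,B(T)D(t).
\]
For one sufficiently large $K$ we get $B(T)\le C_K+B(T)/2$ for all $T$. So $tQ(t)/D(t)$ is bounded for large $t$.

It follows that, for all large $K$, the second term in \eqref{Qeq} is at most $CK^{-1/2}D(t)$. The first term divided by $D(t)$ tends to $c_\theta\sigma([0,K])$. Letting $K\to\infty$, we obtain
\[
\frac{tQ(t)}{D(t)}\to c_\theta\int e^{-\theta y}U^\pm(\dd y).
\]
The right side is the Laplace transform of $U^+([0,y])\ell(\dd y)$ for the sign $+$, and of $U^-([0,y))\ell(\dd y)$ for the sign $-$. Since $\theta>0$ is arbitrary, the continuity theorem for Laplace transforms completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:local}]
Let $\varepsilon>0$, and let $g$ be continuous on $\G_+$ with $|g(y)|\le e^{-\varepsilon y}$. We show that
\begin{equation}\label{goal}
\frac{t}{D(t)}\,\bE^*_x[g(\xi_t);\tau>t]\to U^-([0,x])\int_{\G_+}g(y)U^+([0,y])\,\ell(\dd y).
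\end{equation}
The events $\{\tau>t\}$ and $\{\underline\xi_t\ge0\}$ differ at most by $\{\tau=t\}$, and they coincide in discrete time. Put $\Gamma(z,w):=1_{\{z\le x\}}g(x-z+w)$. Splitting the convolution \eqref{WH} at $t/2$, we find that, for almost every $t>0$,
\begin{align}
\bE^*_x[g(\xi_t);\tau>t]={}&\int_{[0,t/2]\times\G_+}\cU^-(\dd s,\dd z)\int q^+_{t-s}(\dd w)\,\Gamma(z,w)\notag\\
&+\int_{[0,t/2)\times\G_+}\cU^+(\dd s,\dd w)\int q^-_{t-s}(\dd z)\,\Gamma(z,w).\label{split}
\end{align}
We have $|\Gamma(z,w)|\le e^{\varepsilon x}e^{-\varepsilon z}e^{-\varepsilon w}$. By Lemma \ref{L:ladder} and \eqref{key}, for large $K$ the range $s>K$ contributes to \eqref{split} at most
\[
C\int_{(K,t/2]}\frac{D(s)}{s}\,\frac{D(t-s)}{t-s}\,\dd s\le\frac{C}{\sqrt K}\,\frac{D(t)}{t}.
\]
In the range $s\le K$ we use Lemmas \ref{L:ratio} and \ref{L:ladder} and dominated convergence. The jump of $\Gamma$ at $z=x$ is harmless: the limit measure has no atoms if $\G=\R$, and the topology is discrete if $\G=\Z$. Letting $K\to\infty$, we see that the right side of \eqref{split}, multiplied by $t/D(t)$, converges to
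\[
\int U^-(\dd z)\int\ell(\dd w)\,U^+([0,w])\,\Gamma(z,w)+\int U^+(\dd w)\int\ell(\dd z)\,U^-([0,z))\,\Gamma(z,w).
\]
Substitute $y=x-z+w$ in the inner integrals. The limit becomes
\[
\int_{\G_+}g(y)\big[(U^-\otimes U^+)(E_1(y))+(U^-\otimes U^+)(E_2(y))\big]\ell(\dd y),
\]
where
\begin{align*}
E_1(y)&=\{(z,w)\in\G_+^2:\ z\le x,\ w-z\le y-x\},\\
E_2(y)&=\{(z,w)\in\G_+^2:\ w\le y,\ w-z>y-x\}.
\end{align*}
These two sets form a partition of $\{(z,w)\in\G_+^2:z\le x,\ w\le y\}$. This proves \eqref{goal} outside a null set of times. The left side of \eqref{goal} is right-continuous in $t$, so the exceptional set can be removed.

Statement \eqref{goal} says that the finite measures $tD(t)^{-1}e^{-\varepsilon y}\bP^*_x(\xi_t\in\dd y,\tau>t)$ converge weakly to a measure which is absolutely continuous with respect to $\ell$. So \eqref{goal} remains true if $g$ is only continuous $\ell$-a.e. Take $g(y)=e^{-\lambda_*y}f(y)$ and $\varepsilon=\lambda_*-\theta$, and use \eqref{esscher}. This gives the first assertion. If $\G=\Z$, then $\bP_x(\xi_t=y)\sim e^{\lambda_*(x-y)-\rho t}D(t)$ by Lemma \ref{L:ratio}, and \eqref{ballot} follows.
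\end{proof}

\begin{proof}[Proof of Theorem \ref{T:yaglom}]
(1) Since $\lambda_*>0$, Theorem \ref{T:local} applies to all bounded $\ell$-a.e. continuous $f$. This gives the convergence to $\nu$. Put $c_*=\int_{\G_+}e^{-\lambda_*y}\ell(\dd y)$. Then $\int\widehat h\,\dd\ell=\kappa c_*$, so
\begin{equation}\label{surv2}
\bP_x(\tau>t)\sim\kappa c_*h(x)\,e^{-\rho t}D(t)/t .
\end{equation}
By Lemma \ref{L:ratio}, $\bP_0(\xi_t\ge0)=e^{-\rho t}\bE^*_0[e^{-\lambda_*\xi_t};\xi_t\ge0]\sim c_*e^{-\rho t}D(t)$. This proves \eqref{surv}.

Let $f$ be bounded and continuous. If $\G=\R$, then $P_sf$ is continuous at every $y$ with $\bP_0(\underline\xi_s=-y)=0$, hence $\ell$-a.e. Divide the identity $P_{t+s}f(x)=P_t(P_sf)(x)$ by $\bP_x(\tau>t)$ and let $t\to\infty$. By \eqref{surv2}, we get $e^{-\rho s}\nu(f)=\nu(P_sf)$.

(2) Now $\int\widehat h\,\dd\ell=\infty$. For $A'>A$, Theorem \ref{T:local} gives
\[
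\limsup_{t\to\infty}\bP_x(\xi_t\le A\,|\,\tau>t)\le\int_{[0,A]}\widehat h\,\dd\ell\Big/\int_{[0,A']}\widehat h\,\dd\ell,
\]
and the right side tends to $0$ as $A'\to\infty$. Since $\bP_y(\tau>s)\to1$ as $y\to\infty$, the Markov property at time $t$ gives $\bP_x(\tau>t+s)\sim\bP_x(\tau>t)$.

(3) For $\lambda_*>0$ this follows from \eqref{surv2}. Let $\lambda_*=0$, so that $\bP^*=\bP$ and $\rho=0$. Below, convolutions are in time, and identities hold for almost every $t$. Put
\[
S_x(t)=\bP_x(\tau>t),\qquad \cU_x(\dd s)=\cU^-(\dd s,[0,x]),\qquad \mathcal N(\dd s)=\cU^+(\dd s,\G_+).
\]
The total mass of $\cU_x$ is $h(x)$, and $S_x=\cU_x*\mathcal N$ by \eqref{WH}. For $t>0$ let $a_x(t)=\bP_0(\xi_t\ge-x)$ and $a(t)=\bP_0(\xi_t\ge0)$, and set $a_x(0)=a(0)=0$. By \eqref{baxter}, $t\mathcal N=a*\mathcal N$ and $0\le t\,\cU_x\le(a_x-a)*\cU_x$. Since $tS_x=(t\,\cU_x)*\mathcal N+\cU_x*(t\mathcal N)$, we get
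\begin{equation}\label{sandwich}
a*S_x\le tS_x\le a_x*S_x .
\end{equation}

Let $b_K(t)=t^{-1}D(t)1_{\{t>K\}}$ with $K$ large. By Lemma \ref{L:ratio}, $D(t)=o(a(t))$, $a_x(t)\sim a(t)$ and $a(t)=e^{-o(t)}$. Hence \eqref{bridge} gives, for $K<s<t$,
\[
D(s)a_x(t-s)\le2\,\bP_0(0\le\xi_s<1,\ \xi_t\ge-x)\le\frac{C\,a(t)}{\sqrt{1+s\wedge(t-s)}}.
\]
Together with \eqref{integral}, this shows that $tb_K+b_K*a_x\le\varepsilon_Ka$, where $\varepsilon_K\to0$ as $K\to\infty$. By \eqref{sandwich},
\[
t(b_K*S_x)=(tb_K)*S_x+b_K*(tS_x)\le(tb_K+b_K*a_x)*S_x\le\varepsilon_K\,tS_x .
\]
By Lemma \ref{L:ladder}, $\cU_{x'}(\dd s)\le Cb_K(s)\dd s$ on $\{s>K\}$. By (2) and monotonicity, $S_x(t-s)\sim S_x(t)$ uniformly in $s\le K$. Therefore $\cU_{x'}*S_x\sim h(x')S_x$. In the same way $\cU_x*S_{x'}\sim h(x)S_{x'}$. Both convolutions equal $\cU_x*\cU_{x'}*\mathcal N$. So $S_x(t)/S_{x'}(t)\to h(x)/h(x')$, first outside a null set of times and then, by right-continuity, without restriction. Combining this with (2) completes the proof.
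\end{proof}

\section{Proof of Theorem \ref{T:kesten}}\label{S:kesten}

An oscillating walk has $\lambda_*=0$, since otherwise $e^{\lambda_*\xi_n}\to0$ almost surely. Thus $h(x)=U^-([0,x])$, and $h(0)=1$ by \eqref{dual}. Put $f_x(n)=\bP_x(\tau=n)$ and $v_j(x)=\cU^-(\{j\},[0,x])$, so that $\sum_{j\ge0}v_j(x)=h(x)$. By Lemma \ref{L:ladder},
\begin{equation}\label{vj}
\frac{j\,v_j(x)}{D(j)}\to H(x):=\sum_{z=0}^{x-1}h(z).
\end{equation}
Note that $H(1)=1$. Since $f_x(n)\ge\bP_x(\xi_{n-1}=0,\tau>n-1)\bP_0(\xi_1<0)$, Theorem \ref{T:local} gives, for large $n$,
\begin{equation}\label{flower}
f_x(n)\ge cD(n)/n=e^{-o(n)},\qquad v_n(1)\le Cf_0(n).
\end{equation}

{\bf Step 1.} We show that $f_0(n+1)/f_0(n)\to1$, by an insertion argument in the spirit of Kingman and Orey \cite{KO}. By \eqref{ballot}, for every large $k$ there is a sequence $\omega$ of $k$ steps which has probability $p_\omega>0$, sum zero and non-negative partial sums. Inserting $\omega$ anywhere before the last step of a path with $\tau=n$ gives a path with $\tau=n+k$. Deleting an occurrence of $\omega$ reverses this operation. Hence
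\[
n\,p_\omega f_0(n)=\bE_0[N_\omega;\,\tau=n+k],
\]
where $N_\omega$ is the number of $i\in\{0,\dots,n-1\}$ such that steps $i+1,\dots,i+k$ form $\omega$. For each $\varepsilon>0$, the probability that $|N_\omega/n-p_\omega|>\varepsilon$ is exponentially small in $n$. By \eqref{flower}, $f_0(n+k)/f_0(n)\to1$. Applying this to $k$ and $k+1$ proves the claim.

By \eqref{ballot}, for each $x$ there is $k$ with $\bP_0(\xi_k=x,\tau>k)>0$. The Markov property gives $f_0(n+k)\ge cf_x(n)$. So $f_x(n)/f_0(n)$ is bounded for large $n$. Take any subsequence along which $f_x(n)/f_0(n)\to g(x)$ for all $x\ge0$. It suffices to show that $g=h$.

{\bf Step 2.} By \eqref{dual} and \eqref{WH}, $\bP_x(\tau>n)=\sum_{j=0}^nv_j(x)\bP_0(\tau>n-j)$. Taking differences, we get
\begin{equation}\label{fx}
f_x(n)=\sum_{j=0}^{n-1}v_j(x)f_0(n-j)-v_n(x).
\end{equation}
Take $x=1$ and keep only the terms with $j\le K$ or $j\ge n-K$. By Step 1, \eqref{vj} and \eqref{flower},
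\[
g(1)\ge\sum_{j\le K}v_j(1)-C\,\bP_0(\tau>K).
\]
Since $\tau<\infty$ almost surely, $\eta:=g(1)-h(1)\ge0$.

Now fix $x$ and put $d_j=v_j(x)-H(x)v_j(1)$. By \eqref{vj}, $d_j=o(v_j(1))$. By \eqref{fx},
\[
f_x(n)-H(x)f_1(n)=\sum_{j=0}^{n-1}d_jf_0(n-j)-d_n .
\]
We have $\sum_{j<n}v_j(1)f_0(n-j)=f_1(n)+v_n(1)\le Cf_0(n)$. So the terms with $j>K$, together with $d_n$, contribute at most $\varepsilon_Kf_0(n)$, where $\varepsilon_K\to0$. Divide by $f_0(n)$, and let $n\to\infty$ and then $K\to\infty$. We obtain $g(x)-H(x)g(1)=\sum_jd_j=h(x)-H(x)h(1)$. In other words, $g=h+\eta H$.

{\bf Step 3.} By \eqref{dual} and oscillation,
\[
\bE_0[h(\xi_1);\xi_1\ge0]=\sum_{j\ge0}\bP_0(\xi_1<0,\dots,\xi_j<0,\ \xi_{j+1}\ge0)=1.
\]
For $n\ge1$ we have $f_0(n+1)=\bE_0[f_{\xi_1}(n);\xi_1\ge0]$. So Step 1 and Fatou's lemma give
\[
1\ge\bE_0[g(\xi_1);\xi_1\ge0]=1+\eta\,\bE_0[H(\xi_1);\xi_1\ge0].
\]
The last expectation is positive by {\bf (A1)}. Hence $\eta=0$ and $g=h$. \qed

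\section{Proof of Theorem \ref{T:survival} and Theorem \ref{T:branchingyaglom}}\label{S:branching}

For Borel $g:\G_+\to[0,1]$, define
\[
V_tg(x):=1-\E_x\prod_{y\in Z_t}(1-g(y)),
\]
where the points are counted with multiplicity. The branching property gives $V_{t+s}=V_tV_s$. Put
\[
u_t(x):=V_t1(x)=\P_x(\zeta>t),\qquad n_t(x):=e^{rt}\bP_x(\tau>t).
\]
By \eqref{mto}, $V_tg\le u_t\le n_t$.

Let $\mathcal C$ be the class of $\ell$-a.e. continuous Borel functions $g:\G_+\to[0,1]$. Then $V_t\mathcal C\subset\mathcal C$. To see this when $\G=\R$, run the process without killing from the origin and shift it by $x$. By Fubini's theorem, for almost every $x$, almost surely no particle at time $t$ is at a discontinuity of $g$, and no ancestral path has infimum exactly $0$. At such an $x$, the function $V_tg$ is continuous by dominated convergence.

For $v\in(0,1]$, let
\[
\Phi(v):=\beta\sum_{k\ge2}p_k\big((1-v)^k-1+kv\big),\qquad \varphi(v):=\Phi(v)/v,
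\]
and put $\Phi(0)=\varphi(0)=0$. The function $\Phi$ is convex and non-decreasing, and $\varphi$ is non-decreasing and bounded by $\beta m$. Also, $\varphi(v)$ is bounded above and below by constant multiples of $\sum_{k\ge2}kp_k\min(1,kv)$. Hence, for any $c>0$ and $b\in(0,1]$,
\begin{equation}\label{phi}
\eqref{LlogL}\text{ holds}\quad\Longleftrightarrow\quad\int_0^\infty\varphi(be^{-cs})\,\dd s<\infty .
\end{equation}
Conditioning on the first branching time gives the standard equation
\begin{equation}\label{duhamel}
V_tg=e^{rt}P_tg-\int_0^te^{r(t-s)}P_{t-s}\Phi(V_sg)\,\dd s .
\end{equation}
We may view it as a linear equation with the bounded potential $\varphi(V_sg)$. As in \cite[Lemma 4.2]{RSZ}, this gives the Feynman--Kac representation
\begin{equation}\label{FK}
V_tg(x)=e^{rt}\,\bE_x\Big[g(\xi_t)\exp\Big(-\int_0^t\varphi\big(V_sg(\xi_{t-s})\big)\dd s\Big);\ \tau>t\Big].
\end{equation}

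In the next three lemmas we assume that $\lambda_*>0$, and we put $\gamma:=\rho-r$.

\begin{lemma}\label{L:upper}
For $g\in\mathcal C$, the quantity $G_R(g):=e^{\gamma R}\nu(V_Rg)$ decreases to a limit $G(g)$ as $R\to\infty$. For $x>0$ and $R\ge0$,
\begin{equation}\label{GR}
V_tg(x)\le e^{r(t-R)}P_{t-R}V_Rg(x)=\big(G_R(g)+o(1)\big)\,n_t(x),\qquad t\to\infty .
\end{equation}
In particular, $\limsup_{t\to\infty}V_tg(x)/n_t(x)\le G(g)$.
\end{lemma}

\begin{proof}
Integrating \eqref{duhamel} against $\nu$ and using $\nu P_s=e^{-\rho s}\nu$, we get
\begin{equation}\label{Gint}
G_R(g)=\nu(g)-\int_0^Re^{\gamma s}\nu\big(\Phi(V_sg)\big)\dd s .
\end{equation}
This proves the first assertion. The inequality in \eqref{GR} follows from \eqref{duhamel} applied to $V_Rg$. The equality follows from Theorem \ref{T:yaglom}(1) and (3), since $V_Rg\in\mathcal C$.
\end{proof}

\begin{lemma}\label{L:sufficient}
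If \eqref{LlogL} holds and $r<r_*$, then $V_tg(x)/n_t(x)\to G(g)$ for all $g\in\mathcal C$ and $x>0$. Moreover, $G(1)>0$.
\end{lemma}

\begin{proof}
For $0\le R\le t$, define
\begin{align*}
\mathcal E_t(R)&:=\bE_x\Big[\int_R^t\varphi\big(u_s(\xi_{t-s})\big)\dd s\ \Big|\ \tau>t\Big]\\
&\phantom{:}=\frac1{n_t(x)}\int_R^te^{r(t-s)}P_{t-s}\big[n_s\varphi(u_s)\big](x)\,\dd s .
\end{align*}
We first bound this quantity. The left derivative of $\lambda\mapsto(r+\Psi(\lambda))/\lambda$ at $\lambda_*$ is $(r_*-r)/\lambda_*^2>0$. So there is $\lambda\in(0,\lambda_*)$ with $\lambda_*(r+\Psi(\lambda))/\lambda<-\gamma$. Choose $\theta\in(\lambda,\lambda_*)$ close to $\lambda_*$, and then $\varepsilon>0$ small, so that
\[
\frac\theta\lambda\big(r+\Psi(\lambda)\big)+\Big(\frac\theta\lambda-1\Big)\varepsilon\le-\gamma-2\varepsilon .
\]
Markov's inequality gives $n_s(y)\le e^{rs}\bP_y(\xi_s\ge0)\le e^{\lambda y+(r+\Psi(\lambda))s}$. Therefore
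\[
n_s(y)1_{\{n_s(y)>e^{-\varepsilon s}\}}\le n_s(y)^{\theta/\lambda}e^{(\theta/\lambda-1)\varepsilon s}\le e^{\theta y-(\gamma+2\varepsilon)s}.
\]
Since $u_s\le n_s$ and $\varphi\le\beta m$, it follows that
\[
n_s(y)\varphi(u_s(y))\le n_s(y)\varphi(e^{-\varepsilon s})+\beta m\,e^{\theta y-(\gamma+2\varepsilon)s}.
\]
We have $e^{r(t-s)}P_{t-s}n_s=n_t$. By Theorem \ref{T:local} with $f(y)=e^{\theta y}$, together with \eqref{potter} and \eqref{surv2},
\[
e^{r(t-s)}\bE_x\big[e^{\theta\xi_{t-s}};\tau>t-s\big]\le Ce^{-\gamma(t-s)}\frac{D(t-s)}{1+t-s}\le Ce^{(\gamma+\varepsilon)s}n_t(x)
\]
for all $0\le s\le t$. Consequently,
\begin{equation}\label{Ebound}
\sup_{t\ge R}\mathcal E_t(R)\le\int_R^\infty\big(\varphi(e^{-\varepsilon s})+Ce^{-\varepsilon s}\big)\dd s .
\end{equation}
By \eqref{phi}, the right side is finite and tends to $0$ as $R\to\infty$.

By the Markov property, $e^{r(t-R)}P_{t-R}V_Rg(x)$ equals the right side of \eqref{FK} with the integral restricted to $[0,R]$. Since $1-e^{-z}\le z$ and $V_sg\le u_s$,
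\[
0\le e^{r(t-R)}P_{t-R}V_Rg(x)-V_tg(x)\le\mathcal E_t(R)\,n_t(x).
\]
The convergence now follows from \eqref{GR} and \eqref{Ebound}. Finally, Jensen's inequality in \eqref{FK} gives $u_t(x)/n_t(x)\ge e^{-\mathcal E_t(0)}$, so $G(1)>0$.
\end{proof}

\begin{lemma}\label{L:necessary}
If $G(1)>0$, then \eqref{LlogL} holds and $r<r_*$.
\end{lemma}

\begin{proof}
Put $b=G(1)\in(0,1]$. Then $1\ge\nu(u_s)\ge be^{-\gamma s}$ for all $s$, so $\gamma\ge0$. By \eqref{Gint} and Jensen's inequality,
\[
1\ge\int_0^\infty e^{\gamma s}\Phi(be^{-\gamma s})\,\dd s=b\int_0^\infty\varphi(be^{-\gamma s})\,\dd s .
\]
If $\gamma=0$, then $r=\rho>0$, so $m>1$ and $\varphi(b)>0$. The integral would then be infinite. Thus $\gamma>0$, and \eqref{LlogL} follows from \eqref{phi}.

Suppose now that $r\ge r_*$. Put $d=-\Psi'(\lambda_*-)=-\bE^*_0\xi_1$. Then $0<\gamma\le\lambda_*d$. In particular, $\xi$ drifts to $-\infty$ under $\bP^*_0$. Hence $U^+$ is finite, and $\nu(\dd y)\le Ce^{-\lambda_*y}\ell(\dd y)$. For $K\ge1$ and integers $j\ge0$, let
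\[
y_j:=\lambda_*^{-1}\big(\gamma j+2\log(1+j)+K\big).
\]
Start the branching process from one particle with law $\nu$, and let $R$ be an integer. The mean measure of $Z_s$ is $e^{-\gamma s}\nu$. So the probability that, for some $j\le R$, a particle alive at time $R-j$ lies above $y_j$ is at most
\[
\sum_{j=0}^Re^{-\gamma(R-j)}\nu((y_j,\infty))\le Ce^{-K}e^{-\gamma R}.
\]
Next consider the particles alive at time $R$ whose ancestor at time $R-j$ lies at or below $y_j$ for every $j\le R$. By the many-to-one formula and \eqref{esscher}, their expected number is at most
\[
Ce^{-\gamma R}\int_\G\ell(\dd y)\,\bE^*_y\big[e^{-\lambda_*\xi_R};\ \xi_R\ge0,\ \xi_{R-j}\le y_j\text{ for all }j\le R\big].
\]
Take the endpoint $z=\xi_R$ as the variable of integration and reverse the increments. The integral becomes
\[
\int_{\G_+}e^{-\lambda_*z}\,\bP^*_0(z-\xi_j\le y_j\text{ for all }j\le R)\,\ell(\dd z).
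\]
Adding the two bounds, we obtain
\begin{equation}\label{trunc}
G_R(1)\le Ce^{-K}+C\,\bP^*_0(-\xi_j\le y_j\text{ for all }j\le R).
\end{equation}
Under $\bP^*_0$, $W_j:=-\xi_j-dj$ is a non-degenerate random walk with mean zero. By a theorem of Stone \cite{St69}, any such walk satisfies $\limsup_jW_j/\sqrt j=\infty$ almost surely. On the other hand, $y_j-dj\le\lambda_*^{-1}(2\log(1+j)+K)$. So the last probability in \eqref{trunc} tends to $0$ as $R\to\infty$. Letting $K\to\infty$ gives $G(1)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:survival}]
(1) Suppose first that $\lambda_*>0$. If \eqref{LlogL} holds and $r<r_*$, then Lemma \ref{L:sufficient} gives $C_*=G(1)>0$. Otherwise $G(1)=0$ by Lemma \ref{L:necessary}, and then $C_*=0$ by Lemma \ref{L:upper}.

Now let $\lambda_*\le0$. Let $\bar u_t$ be the probability of survival to time $t$ when there is no killing. Then $u_t\le\bar u_t$ and $e^{-rt}\bar u_t=\exp(-\int_0^t\varphi(\bar u_s)\dd s)$. By \eqref{FK} and \eqref{duhamel}, for $t\ge R$,
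\[
e^{-rt}\bar u_t\le\frac{u_t(x)}{n_t(x)}\le e^{-rR}\bar u_R\,\frac{\bP_x(\tau>t-R)}{\bP_x(\tau>t)} .
\]
By Theorem \ref{T:yaglom}(2), $C_*$ exists and equals $\lim_te^{-rt}\bar u_t$. This limit is zero if $m\ge1$, because $p_1\ne1$. If $m<1$, it is positive if and only if \eqref{LlogL} holds; see \cite[Theorem 2.4, p.~121]{AH}. Since $r_*=0$, this proves (1).

(2) The upper bound follows from $u_t\le n_t$ and \eqref{surv2}. For the lower bound, fix an integer $M\ge1$. Delete every litter of more than $M$ children. Whenever a particle makes a jump of size $y>M$, delete it with probability $1-e^{-(y-M)^2}$.

The remaining particles form a branching killed L\'evy process with bounded offspring numbers. Denote its growth rate by $r_M$ and the Laplace exponent of its motion by $\Psi_M$. The L\'evy measure has only been multiplied by a positive function on $(M,\infty)$, so {\bf (A1)} and {\bf (A2)} still hold. The function $\Psi_M$ is finite on $[0,\infty)$, and $\Psi_M-\Psi$ is non-increasing on $[0,\lambda_*]$. So the minimizer of $\Psi_M$ is positive, and $\Psi_M'$ vanishes there.

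As $M\to\infty$, the continuous functions $r_M+\Psi_M$ increase to $r+\Psi$ on $[0,\infty)$, and each of them tends to infinity at infinity. By compactness, their minima $-\gamma_M$ increase to $-\gamma<0$. Lemma \ref{L:sufficient} therefore applies to the thinned process. With \eqref{surv2}, it gives $\liminf_tt^{-1}\log u_t(x)\ge-\gamma_M$. Letting $M\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:branchingyaglom}]
By \eqref{mto}, the mean measure of $Z_t$ given $\zeta>t$ is
\begin{equation}\label{mean}
\frac{n_t(x)}{u_t(x)}\,\bP_x(\xi_t\in\cdot\,|\,\tau>t),
\end{equation}
and $n_t(x)/u_t(x)\to1/C_*<\infty$. Part (2) now follows from Theorem \ref{T:yaglom}(2).

Let $\lambda_*>0$. Then \eqref{mean} converges weakly to $\nu/C_*$, so the conditional laws of $Z_t$ are tight as $t\to\infty$. The mean measure of any limit point $\mathbf Q$ is at most $\nu/C_*$, hence absolutely continuous with respect to $\ell$. Thus, for $g\in\mathcal C$, the bounded functional $Z\mapsto\prod_{y\in Z}(1-g(y))$ is continuous $\mathbf Q$-almost everywhere. By Lemma \ref{L:sufficient},
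\begin{equation}\label{Q}
1-\int\prod_{y\in Z}(1-g(y))\,\mathbf Q(\dd Z)=\lim_{t\to\infty}\frac{V_tg(x)}{u_t(x)}=\frac{G(g)}{G(1)},\qquad g\in\mathcal C.
\end{equation}
These functionals determine $\mathbf Q$. So the conditional laws converge, and the limit does not depend on $x$. Taking $g=1$ shows that $\mathbf Q(Z\ne0)=1$.

Finally, $G_R(V_sg)=e^{-\gamma s}G_{R+s}(g)$, so $G(V_sg)=e^{-\gamma s}G(g)$. By the branching property and \eqref{Q} applied to $V_sg$,
\[
1-\E_{\mathbf Q}\prod_{y\in Z_s}(1-g(y))=e^{-\gamma s}\,\frac{G(g)}{G(1)},\qquad g\in\mathcal C.
\]
Comparing this with \eqref{Q}, we conclude that $\P_{\mathbf Q}(Z_s\in\cdot\,,\,\zeta>s)=e^{-\gamma s}\mathbf Q$.
\end{proof}

\end{document}
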